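\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{\bf Convergence to a single profile for reaction-diffusion equations with arbitrary smooth nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded nonnegative solutions of $u_t=\Delta u+f(u)$ in $\R^N$, $N\ge3$, with compactly supported initial data. For every smooth $f$ with $f(0)=0$ we prove that the solution converges, up to a bounded translation, to a single stationary solution, which is constant or radially decreasing. The data need not be symmetric, the zeros of $f$ may be arbitrarily degenerate, and the ground states may form continua. Outside two explicit exceptional situations the translation converges too. In particular, for smooth bistable and ignition nonlinearities every solution propagates, goes extinct, or converges uniformly to one ground state.
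\end{abstract}

\section{Introduction}

This paper is about the long time behavior of bounded solutions of the Cauchy problem
\begin{equation}\label{main}
u_t=\Delta u+f(u),\qquad x\in\R^N,\ t>0,\qquad N\ge3,
\end{equation}
\begin{equation}\label{initial}
u(x,0)=\phi(x)\ge0,\qquad \phi\in L^\infty(\R^N),\qquad \operatorname{supp}\phi\subset B_d,
\end{equation}
where $B_d$ is the ball of radius $d$ about the origin. Of the nonlinearity we ask only that
\begin{equation}\label{condition}
f\in C^\infty([0,\infty)),\qquad f(0)=0.
\end{equation}
In models of combustion and population growth, small data typically lead to \emph{extinction} and large data to \emph{propagation}. The question going back to Kanel' \cite{K} and to Aronson and Weinberger \cite{AW} is what else can happen, and in particular what the solutions on the threshold between these two behaviors do.

In one dimension the answer is known. After the work of Zlato\v s \cite{Z} on characteristic functions of intervals, Du and Matano \cite{DM} proved that for any locally Lipschitz $f$ with $f(0)=0$, every bounded nonnegative solution with compactly supported data converges to a stationary solution. Muratov and Zhong \cite{MZ1} treated symmetric decreasing $L^2$ data by energy methods, and Matano and Pol\'a\v cik \cite{MP} treated general decaying data. The general theorems of \cite{DM,MP} rest on the zero number, which has no counterpart for non-radial solutions in higher dimensions.

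For $N\ge2$, convergence of localized solutions was proved for particular nonlinearities in \cite{CPE,FeP}, and for general $f$ with $f'(0)<0$ by Busca, Jendoubi and Pol\'a\v cik \cite{BJP} and F\"oldes and Pol\'a\v cik \cite{FoP}. Sharpness of the threshold in that setting is due to Pol\'a\v cik \cite{P}, and Restrepo \cite{R} recently removed the support condition for a class of such nonlinearities. The result closest to ours is the theorem of Du and Pol\'a\v cik \cite{DP}, which extends \cite{DM} to $\R^N$ when certain zeros of $f$ are nondegenerate. In these works the linearization at the limit has a spectral gap. This excludes, for instance, the threshold solutions of the ignition equation.

Without a gap, Muratov and Zhong \cite{MZ2} obtained convergence of radial decreasing threshold solutions under the hypothesis that the set of ground states is totally disconnected, and asked whether this hypothesis can be relaxed. For radial solutions of the porous medium equation with combustion, see Zhou \cite{Zh}. Some localization is necessary: Pol\'a\v cik and Yanagida \cite{PY} found radial solutions with slowly decaying data that do not converge.

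Here we show that for $N\ge3$ no nondegeneracy is needed. Under \eqref{initial} and \eqref{condition} alone, every bounded solution converges to one stationary profile, up to a bounded translation. The translation also converges, except possibly in two situations: the profile tends at infinity to a positive zero of $f$ of infinite order, or to a zero whose order and dimension are one of five listed pairs. We do not settle the convergence of the translation in those two situations. We also do not treat $N=2$, and we use more smoothness of $f$ than \cite{DP}.

The proof has two main ingredients. The first is a one-sided energy inequality. When a front propagates, the energy tends to $-\infty$ and the total dissipation is infinite. Nevertheless, the dissipation is always finite on the set where the solution will later be smaller than it is now. The second is a substitute for the zero number. We show that a solution can move along a continuum of ground states only by drawing on a region of excess or deficit in its tail that was already present at a fixed earlier time. These regions turn out to be ordered by their distance from the origin, so that only finitely many are available.

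The plan is as follows. Section \ref{s:prelim} contains the energy inequality and its first consequences. In Section \ref{s:general} we state our convergence results, Theorems \ref{t:profile} and \ref{t:center}, and describe the limit set. Section \ref{s:center} controls the center of symmetry, and Section \ref{s:cont} rules out oscillation along continua. In Section \ref{s:classical} we obtain Theorem \ref{t:classical} on bistable, ignition and monostable nonlinearities.

\section{Preliminaries}\label{s:prelim}

Throughout, $u$ is a bounded solution of \eqref{main}--\eqref{condition}, and $f$ is extended smoothly to $\R$. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when both $X\lesssim Y$ and $Y\lesssim X$. We denote the radial variable by $r$ and put $2^*=2N/(N-2)$.

All derivatives of $u$ are bounded for $t\ge1$. Comparison with the heat equation shows that $u$ and its derivatives have Gaussian decay in $x$, locally uniformly in $t>0$, and that
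\begin{equation}\label{far}
u(x,t)\le e^{-|x|}\qquad\text{for } |x|\ge Ct,\ t\ge1.
\end{equation}
The following reflection property is due to Jones \cite{J}; see also \cite{DP}.

\begin{lemma}\label{l:refl}
Let $|e|=1$, $\lambda\ge d$ and $t>0$. Then $u(x,t)\le u(x+2(\lambda-x\cdot e)e,t)$ whenever $x\cdot e\ge\lambda$. Consequently $\partial_eu\le0$ where $x\cdot e\ge d$, and
\begin{equation}\label{jones}
u(x,t)\le u(y,t)\ \text{ if }|x|\ge|y|+2d,\qquad |x\wedge\nabla u|\le d|\nabla u|.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is the comparison principle in the half-space, and the second follows from it. If $|x|\ge|y|+2d$, the hyperplane bisecting $x$ and $y$ separates $x$ from $B_d$. If the last inequality failed at $x$, there would be a unit vector $e$ with $x\cdot e>d$ and $\partial_eu(x,t)>0$.
\end{proof}

As in \cite{M,MZ1}, we use the functionals
\[
\Phi_c[w]:=\int_{\R^N}e^{c\cdot x}\Big(\frac12|\nabla w|^2+V(w)\Big)dx,\qquad E:=\Phi_0,\qquad V(w):=-\int_0^wf(s)\,ds,
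\]
where $c\in\R^N$. The function $\tilde u(x,t):=u(x+ct,t)$ satisfies $\frac d{dt}\Phi_c[\tilde u]=-\int e^{c\cdot x}\tilde u_t^2\,dx$. Let
\[
\cN_c:=\{(x,t):\ t\ge1,\ \tilde u(x,s)<\tilde u(x,t)\text{ for some }s>t\}.
\]
This set contains all points with $t\ge1$ and $\tilde u_t<0$. Our basic estimate is the following.

\begin{prop}\label{p:onesided}
There is a constant $C$ such that for all $|c|\le1$
\begin{equation}\label{diss}
\iint_{\cN_c}e^{c\cdot x}\tilde u_t^2\,dx\,dt\le C,
\end{equation}
and for all $T\ge1$ and all $g\in H^1(\R^N)$ with $0\le g\le u(\cdot,T)$
\begin{equation}\label{drop}
E[u(\cdot,T)]-E[g]\le C.
\end{equation}
\end{prop}

\begin{proof}
Let $0\le g\le\tilde u(\cdot,T)$ with $\Phi_c[g]<\infty$, and let $t_j=1+j(T-1)/n$. Define backwards $g_n:=g$ and $g_j:=\min\{g_{j+1},\tilde u(\cdot,t_j)\}$. Then
\[
\delta_j:=g_{j+1}-g_j\quad\text{satisfies}\quad 0\le\delta_j\le\big(\tilde u(\cdot,t_{j+1})-\tilde u(\cdot,t_j)\big)_+,
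\]
and $g_j=\tilde u(\cdot,t_j)$ wherever $\delta_j>0$. Expanding $\Phi_c$, discarding the term $\frac12|\nabla\delta_j|^2$ and using the equation for $\tilde u$, we get
\[
\Phi_c[g_{j+1}]-\Phi_c[g_j]=\Phi_c[\tilde u(\cdot,t_j)+\delta_j]-\Phi_c[\tilde u(\cdot,t_j)]
\ge-\int e^{c\cdot x}\big(\tilde u_t(\cdot,t_j)_+\,\delta_j+C\delta_j^2\big)dx.
\]
Let $\cN^T$ be the set of $(x,t)$, $1\le t<T$, such that $\tilde u(x,s)<\tilde u(x,t)$ for some $s\in(t,T]$. If $(x,t)\in\cN^T$, then $\delta_j(x)=0$ once $n$ is large and $t_j$ is close to $t$. Also $\Phi_c[g_0]\ge-C\int e^{c\cdot x}\tilde u(x,1)^2dx\ge-C$. Summing over $j$ and letting $n\to\infty$, we obtain by dominated convergence
\[
-C-\Phi_c[g]\le\iint_{(\R^N\times(1,T))\setminus\cN^T}e^{c\cdot x}\tilde u_t^2\,dx\,dt.
\]
Adding the dissipation identity gives
\[
\Phi_c[\tilde u(\cdot,T)]-\Phi_c[g]+\iint_{\cN^T}e^{c\cdot x}\tilde u_t^2\,dx\,dt\le C.
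\]
The choice $c=0$ gives \eqref{drop}. The choice $g=\tilde u(\cdot,T)$, with $T\to\infty$, gives \eqref{diss}.
\end{proof}

Outside $\cN_0$ the solution coincides with $\inf_{s\ge t}u(x,s)$, which is bounded, Lipschitz and nondecreasing in $t$. So for each $x$ the integral of $u_t^2$ over the remaining times $t\ge1$ is at most $\sup|u_t|\sup u$. Together with \eqref{diss} and parabolic estimates for $u_t$, this yields
\begin{equation}\label{local}
\int_2^\infty\|u_t(\cdot,t)\|^2_{L^\infty(B_R)}\,dt<\infty\qquad\text{for every }R>0.
\end{equation}

Let $\omega$ be the set of limits of $u(\cdot,t_n)$ in $C^2_{loc}$, $t_n\to\infty$. By \eqref{local}, every $v\in\omega$ solves
\begin{equation}\label{stationary}
\Delta v+f(v)=0\quad\text{in }\R^N.
\end{equation}
It inherits Lemma \ref{l:refl}, so $v(x)\to\inf v$ as $|x|\to\infty$, and $f(\inf v)=0$. Hence
\[
\gamma:=\inf\{v(x):\ v\in\omega,\ x\in\R^N\}
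\]
is a zero of $f$, and $\liminf_{t\to\infty}u\ge\gamma$ locally uniformly. Taking $g=(u-\zeta)_+$ in \eqref{drop}, we also find that for $v\in\omega$ and compactly supported Lipschitz $\zeta$ with $0\le\zeta\le v$,
\begin{equation}\label{droplim}
\int\Big(\frac12|\nabla v|^2+V(v)-\frac12|\nabla(v-\zeta)|^2-V(v-\zeta)\Big)dx\le C.
\end{equation}

\begin{cor}\label{c:good}
There are $K_0$ and $t_n\to\infty$ such that $u(x,t_n)\le\gamma+K_0|x|^{-(N-2)/2}$ for all $x\ne0$.
\end{cor}

\begin{proof}
Let $u_*(x):=\liminf_{t\to\infty}u(x,t)=\inf_{v\in\omega}v(x)$. Then $\{u>u_*,\ t\ge1\}\subset\cN_0$. By \eqref{diss} and \eqref{local}, if $R_T\to\infty$ slowly enough, the sets $\Omega(t):=B_{R_T}\cup\{u(\cdot,t)>u_*\}$ satisfy $\int_T^{2T}\int_{\Omega(t)}u_t^2\le C$.

At a point where $\partial_iu\ne0$, choose $c=\pm T^{-1/2}e_i$ so that $c\cdot\nabla u<0$. Then $c\cdot x\ge-d$ by Lemma \ref{l:refl}, and
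\[
T^{-1/2}|\partial_iu|\le(u_t+c\cdot\nabla u)_-+|u_t|.
\]
By \eqref{diss}, $\iint e^{c\cdot x-|c|^2t}(u_t+c\cdot\nabla u)_-^2\le C$ for each of these $2N$ vectors. Hence $T^{-1}\int_T^{2T}\int_{\Omega(t)}|\nabla u|^2\le C$. We can thus choose $t_n,R_n\to\infty$ with
\[
\int_{B_{R_n}\cup\{u(\cdot,t_n)>u_*\}}|\nabla u(x,t_n)|^2dx\le C,
\]
and such that $u(\cdot,t_n)\to v_0\in\omega$. In particular $\nabla v_0\in L^2$.

If $s>\gamma$, then $u_*<s$ outside a ball. So the Sobolev inequality bounds $(u(\cdot,t_n)-s)_+$ in $L^{2^*}$ for large $n$, by a constant independent of $s$. Thus $v_0-\gamma\in L^{2^*}$. Since $v_0\ge u_*$, the functions $(u(\cdot,t_n)-v_0)_+$ are bounded in $L^{2^*}$ too, and so are $(u(\cdot,t_n)-\gamma)_+$. The pointwise bound now follows from \eqref{jones}.
\end{proof}

We will use two standard barrier estimates for bounded $z\ge0$ satisfying $z_t\le\Delta z-cz^k$ with $c>0$. If this holds in $B_\rho(x)\times(t-\rho^2,t]$ with $k>1$, or in $B_\rho(x)\times(t-\rho,t]$ with $k=1$, then, respectively,
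\begin{equation}\label{KO}
z(x,t)\lesssim\rho^{-2/(k-1)},\qquad z(x,t)\lesssim e^{-\delta\rho}\quad\text{for some }\delta>0.
\end{equation}
We also need the following case of the convergence theorem of F\"oldes and Pol\'a\v cik \cite{FoP}.

\begin{prop}\label{p:FP}
Let $g$ be smooth, with $g(0)=0$ and $g'(0)<0$. Let $w\ge0$ be a bounded solution of $w_t=\Delta w+g(w)+h(x,t)$ in $\R^N\times(0,\infty)$ that tends to zero as $|x|\to\infty$, uniformly in $t$. Suppose that $h$ and its first derivatives are $O(e^{-\delta t})$ uniformly in $x$, for some $\delta>0$. Then $w(\cdot,t)$ converges uniformly to a single stationary solution, which is either zero or positive and radially decreasing about some point.
\end{prop}

\section{General Nonlinearity}\label{s:general}

Let $k\in\{1,2,\dots,\infty\}$ be the order of $\gamma$ as a zero of $f$. If $k<\infty$, put $\kappa:=f^{(k)}(\gamma)/k!$. Our main results are the following.

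\begin{thm}\label{t:profile}
Let $u$ be a bounded solution of \eqref{main} under \eqref{initial} and \eqref{condition}. Then there are a solution $v$ of \eqref{stationary} and points $x_0(t)\in\overline{B_d}$ such that
\[
\lim_{t\to\infty}u(x+x_0(t),t)=v(x)\quad\text{locally uniformly in }\R^N.
\]
Either $v\equiv\gamma$, or $v$ is radial, strictly decreasing and tends to $\gamma$ at infinity. If $\gamma=0$, the convergence is uniform.
\end{thm}

\begin{thm}\label{t:center}
In Theorem \ref{t:profile} one can take $x_0$ independent of $t$, except possibly when $v$ is not constant and one of the following holds:
\begin{enumerate}
\item $\gamma>0$ and $k=\infty$;
\item $\kappa>0$ and $(N,k)\in\{(3,4),(3,5),(4,3),(5,2),(6,2)\}$.
\end{enumerate}
\end{thm}

The five pairs are those with $N/(N-2)<k\le p_S$, where $p_S:=(N+2)/(N-2)$. Let $q$ be the least integer larger than $p_S$. We distinguish two cases.
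\begin{enumerate}
\item[(F)] $k\le p_S$ and $\kappa>0$.
\item[(S)] All other cases. Then $f'(\gamma+s)\le Cs^{q-1}$ for small $s\ge0$.
\end{enumerate}
In this section we determine the structure of $\omega$, beginning with case (S).

\begin{lemma}\label{l:upper}
In case {\rm(S)}, $u(x,t)\le\gamma+C|x|^{2-N}$ for all $x\neq0$ and all large $t$.
\end{lemma}

\begin{proof}
For $K>K_0$ let $b_K(x):=\gamma+K|x|^{-(N-2)/2}$. Since $q>p_S$, this is a supersolution outside some ball $B_{R_K}$. Suppose that $u\le b_K$ fails at arbitrarily large times. By Corollary \ref{c:good} and comparison, there are $\tau_n\to\infty$ such that $u(\cdot,\tau_n)\le b_K$, with equality at a point of $\overline{B_{R_K}}$. A limit $v\in\omega$ of $u(\cdot,\tau_n)$ satisfies $\gamma<v\le b_K$ and touches $b_K$.

By \eqref{drop} with $g=\min\{u,\gamma\}$,
\[
\int_{\{u>\gamma\}}\Big(\frac12|\nabla u|^2+V(u)-V(\gamma)\Big)dx\le C_1,
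\]
where $C_1$ does not depend on $K$. At $t=\tau_n$ the integrand is bounded below by $-C\min\{1,b_K-\gamma\}^{q+1}\in L^1$. By Fatou's lemma $\nabla v\in L^2$ and $V(v)-V(\gamma)\in L^1$, and the same inequality holds for $v$. The Pohozaev identity then gives
\[
\int|\nabla v|^2dx=N\int\Big(\frac12|\nabla v|^2+V(v)-V(\gamma)\Big)dx\le NC_1.
\]
By the Sobolev inequality and \eqref{jones}, $v\le b_{K_1}$ with $K_1$ independent of $K$. This is a contradiction if $K>K_1$.

So $u\le b_K$ for large $t$. For large $r$ the function $z=(u-\gamma)_+$ then satisfies $z_t\le\Delta z+Cr^{-2-\eps}z$ with some $\eps>0$. Comparison with a multiple of $r^{2-N}(1-r^{-\eps/2})$ finishes the proof.
\end{proof}

\begin{lemma}\label{l:lower}
In case {\rm(S)} with $\gamma>0$, we have $V(s)>V(\gamma)$ for all $s\in[0,\gamma)$. If also $k<\infty$, then $f'\le0$ on a left neighborhood of $\gamma$, and there are $c_0,\delta>0$ such that for large $t$ and $|x|\le c_0t$
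\[
\gamma-u\lesssim t^{-1/(k-1)}\quad\text{if }k\ge2,\qquad \gamma-u\lesssim e^{-\delta t}\quad\text{if }k=1.
\]
\end{lemma}

\begin{proof}
Suppose that $V$ attains its minimum over $[0,\gamma]$ at some $s<\gamma$. By Lemma \ref{l:upper}, the negative part of $V(u)-V(s)$ has bounded integral over $\{u>s\}$. So \eqref{drop} with $g=\min\{u,s\}$ bounds $\nabla(u-s)_+$ in $L^2$, and hence $(u-s)_+$ in $L^{2^*}$. This contradicts $\liminf u\ge\gamma$.

If $k<\infty$, it follows that $f(\gamma-s)\asymp s^k$ and $f'(\gamma-s)\le0$ for $0\le s\le\eta$, with some $\eta>0$. Let $h_c$ minimize $\Phi_c$ among the functions in $H^1_0(B_R)$ with values in $[0,\gamma]$. It solves $\Delta h_c+c\cdot\nabla h_c+f(h_c)=0$ in $B_R$, and $\max h_c<\gamma$. Comparing its energy with that of a cutoff of the constant $\gamma$, we see that $\max h_c>\gamma-\eta$ if $R$ is large and then $|c|=c_1>0$ is small.

Extend $h_c$ by zero and translate its maximum to the origin. For all large $t_0$ and all directions of $c$ we have $u(\cdot,t_0)\ge h_c$, and so $u(x,t)\ge h_c(x-c(t-t_0))$ for $t\ge t_0$. Thus $u\ge\gamma-\eta$ for $|x|\le c_1(t-T)$, with some $T$. Now apply \eqref{KO} to $(\gamma-u)_+$.
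\end{proof}

The nondegenerate case is dealt with by a cutoff argument in the spirit of \cite{DP}.

\begin{lemma}\label{l:nondeg}
If $f'(\gamma)<0$, then Theorem \ref{t:profile} holds with $x_0$ independent of $t$.
\end{lemma}

\begin{proof}
By Lemmas \ref{l:upper} and \ref{l:lower} and by \eqref{KO}, we have $u\ge\gamma-Ce^{-\delta t}$ for $|x|\le c_0t$. Moreover, $u-\gamma$ and its derivatives are $O(e^{-\delta t})$ for $c_0t/4\le|x|\le c_0t/2$. Here $t$ is large and $\delta$ is small. Let $\chi$ be a smooth cutoff, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. After a shift of time, Proposition \ref{p:FP} applies to $w=\chi(|x|-c_0t/3)(u-\gamma+Ce^{-\delta t})$ with $g=f(\gamma+\cdot)$. Uniformity for $\gamma=0$ follows from \eqref{jones}.
\end{proof}

From now on we exclude the case $f'(\gamma)<0$. We write $v_a(r)$ for the radial solution of \eqref{stationary} with $v_a(0)=a$, and set
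\[
a(t):=\max_xu(x,t),\qquad I=[a_-,a_+]:=\Big[\liminf_{t\to\infty}a(t),\ \limsup_{t\to\infty}a(t)\Big].
\]
By Lemma \ref{l:refl}, the maximum is attained in $\overline{B_d}$.

\begin{lemma}\label{l:omega}
Every $v\in\omega$ has the form $v_a(|x-x_0|)$ with $a\in I$ and $|x_0|\le d$, and every $a\in I$ occurs. Either $v_a\equiv\gamma$ or $v_a'<0$ for $r>0$. Uniformly in $a\in I$,
\begin{equation}\label{decay}
0\le v_a-\gamma\lesssim r^{-(N-2)/2},\qquad |f'(s)|\lesssim r^{-2}\ \text{ for }\gamma\le s\le v_a(r),
\end{equation}
unless $\omega=\{\gamma\}$. In case {\rm(F)}, either $\omega=\{\gamma\}$, or $k>N/(N-2)$ and the map
\[
A(a):=\lim_{r\to\infty}r^{N-2}(v_a(r)-\gamma)\in[0,\infty]
\]
is one-to-one on $I$.
\end{lemma}

\begin{proof}
\emph{Step 1: decay.} In case (S), the bounds \eqref{decay} for $v\in\omega$ follow from Lemma \ref{l:upper}, together with \eqref{KO} when $\kappa<0$.

In case (F), fix a smooth radially decreasing $\zeta$ with $\zeta(0)=1$, $\zeta=0$ on $\partial B_1$, and $\Delta\zeta>0$ where $\zeta\le\frac12$. For small $\eps$ and $\rho=C_0\eps^{-(k-1)/2}$ with $C_0$ large, the function $h=\gamma+\eps\zeta(x/\rho)$ is a strict subsolution in $\overline{B_\rho}$. It is therefore also one in a slightly larger ball $B'$, on whose boundary $h<\gamma$.

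Suppose some $v\in\omega$ exceeds $\gamma+\eps$ on $\overline{B_{2\rho}}$. Then $u\ge h$ in $B'$ for all large $t$, so every element of $\omega$ lies above $h$ in $B'$. Sliding $h$ shows that every element of $\omega$ is at least $\gamma+\eps$ everywhere, contrary to the definition of $\gamma$. By \eqref{jones}, we conclude that $v(x)\le\gamma+\eps$ for $|x|\ge2\rho+2d$. If $k=1$, this gives $\omega=\{\gamma\}$. If $k\ge2$, it gives $v-\gamma\lesssim r^{-m}$ with $m:=2/(k-1)\ge(N-2)/2$, and \eqref{decay} follows.

In both cases, the Harnack inequality and interior estimates give $|\nabla v|\lesssim(v-\gamma)/r$ for large $r$. By \eqref{jones}, the oscillation of $v$ on a spherical shell of radius $r$ and bounded width is $O((v-\gamma)/r)=O(r^{-N/2})$.

\emph{Step 2: asymptotics in case {\rm(F)}.} Let $\bar v$ be the spherical mean of $v$, and put $W(y):=r^m(\bar v(r)-\gamma)$, $y=\ln r$. Then $W$ and $W'$ are bounded, and for some $\delta>0$
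\[
W''+(N-2-2m)W'-m(N-2-m)W+\kappa W^k=O(e^{-\delta y}).
\]
If $k<p_S$, then $N-2-2m<0$. Multiplying by $W'$ gives $W'\in L^2$ near $+\infty$, so $W$ tends to an equilibrium: either $0$, or $W_*>0$ with $\kappa W_*^{k-1}=m(N-2-m)$. If $k\le N/(N-2)$, only $0$ is available, and $v-\gamma=o(r^{2-N})$. Since $v-\gamma\ge0$ is superharmonic for large $r$, this forces $v\equiv\gamma$.

If $k=p_S$, we use \eqref{droplim} with $\zeta$ equal to $v-\gamma$ times a cutoff at scale $R$. This bounds $\int_{B_R}(\frac12|\nabla v|^2+V(v)-V(\gamma))$ from above, uniformly in $R$. The boundary terms in the Pohozaev identity on $B_R$ are bounded. Hence $\nabla v\in L^2$, $v-\gamma\in L^{2^*}$, and $W\to0$.

When $k>N/(N-2)$ and $W\to0$, we have $f(v)/(v-\gamma)=o(r^{-2})$. Comparison gives $v-\gamma=O(r^{2-N+\eps})$ for every $\eps>0$. Then $f(v)\in L^1$, and $v-\gamma=O(r^{2-N})$.

\emph{Step 3: symmetry.} In all cases
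\[
\limsup_{|x|\to\infty}\ |x|^2\sup_{\gamma\le s\le v(x)}f'(s)<N^2/4.
\]
Indeed, the left side vanishes unless $W\to W_*$. In that case it equals $(m+2)(N-2-m)$, and $m>(N-2)/2$.

We use moving planes in integral form, as in \cite{T}. For $|\lambda|\le d$ let $w_\lambda(x):=(v(x)-v(x^\lambda))_+$ in $\{x_1>\lambda\}$, where $x^\lambda$ is the reflection of $x$ in $\{x_1=\lambda\}$. By Step 1, $w_\lambda=O(r^{-N/2})$. We test the inequality for $w_\lambda$ with $w_\lambda$ times the square of a cutoff, and use the Hardy inequality in a half-space,
\[
\frac{N^2}4\int\frac{w^2}{|x-\lambda e_1|^2}\,dx\le\int|\nabla w|^2dx .
\]
This shows that $\nabla w_\lambda\in L^2$ and that, for a ball $B$ independent of $\lambda$,
\[
\int|\nabla w_\lambda|^2\lesssim\int_Bw_\lambda^2\lesssim|B\cap\{w_\lambda>0\}|^{2/N}\int|\nabla w_\lambda|^2 .
\]
So $w_\lambda=0$ whenever $|B\cap\{w_\lambda>0\}|$ is small. Starting from $\lambda=d$ and using the strong maximum principle, we can therefore decrease $\lambda$ until $v$ is symmetric about the plane. This happens at some $\lambda\ge-d$. Since the direction is arbitrary, a nonconstant $v$ is radial and strictly decreasing about a point of $\overline{B_d}$. The statements on $I$ follow from the continuity of $a(t)$.

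\emph{Step 4: injectivity.} If two profiles have the same finite value of $A$, their difference $h$ is $o(r^{2-N})$ and satisfies $\Delta h=O(r^{-3})h$. Hence $h\equiv0$. If both have $W\to W_*$, the difference $Z$ of the two functions $W$ tends to zero and solves
\[
Z''+(N-2-2m)Z'+\big((k-1)m(N-2-m)+o(1)\big)Z=0.
\]
Both characteristic roots of the limit equation have positive real parts, so $Z\equiv0$.
\end{proof}

In view of this lemma and \eqref{jones}, Theorem \ref{t:profile} will follow once we show that $a_-=a_+$. We then take for $x_0(t)$ a maximum point of $u(\cdot,t)$.

\section{Center of Symmetry}\label{s:center}

Let $J\subset I\cap(\gamma,\infty)$ be a compact interval. Fix $s_0\in(\gamma,\min J)$ and a smooth function $\Theta$ with $\Theta=0$ on $(-\infty,s_0]$ and $\Theta'>0$ on $(s_0,\infty)$. By \eqref{decay} and \eqref{jones}, the set $\{u(\cdot,t)>s_0\}$ lies in a fixed ball $B_{R_*}$ for large $t$. With $0<\eps_0<\min_{a\in J}\int\Theta(v_a)\,dx$, we define
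\[
\xi(t):=\frac{\int x\,\Theta(u)\,dx}{\max\{\eps_0,\int\Theta(u)\,dx\}},\qquad U(y,t):=u(y+\xi(t),t).
\]
Then $\xi$ is bounded and $|\xi'|\lesssim\|u_t\|_{L^\infty(B_{R_*})}$. So $\xi'\to0$ and $\int^\infty|\xi'|^2dt<\infty$. Moreover, as $t\to\infty$ through times with $a(t)\in J$, or merely with $\operatorname{dist}(a(t),J)\to0$,
\begin{equation}\label{centered}
U(\cdot,t)-v_{a(t)}\to0\ \text{ in }C^2_{loc},\qquad\text{and eventually}\quad \int y\,\Theta(U)\,dy=0.
\end{equation}
The following Liouville property will be used twice.

\begin{lemma}\label{l:liouville}
Let $v=v_a$, $a\in J$, satisfy $v-\gamma=O(r^{2-N})$, and put $L:=\Delta+f'(v)$. Let $w$ solve $w_t=Lw+p(t)\cdot\nabla v$ in $\R^N\times(-\infty,0]$, with $p$ bounded. Suppose that for every $t$ the function $w$ has zero mean on all spheres about the origin, and that $\int y\,\Theta'(v)w\,dy=0$. Suppose also that the mean of $|w|$ on $\partial B_r$ is at most $C(1+r)^\sigma$, with $0\le\sigma<1$. Then $w\equiv0$.
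\end{lemma}

\begin{proof}
Put $\mu_\ell:=\ell(\ell+N-2)$ and $\chi:=-v'>0$. Then $L\chi=\mu_1\chi/r^2$, so the operator $-L+\mu_1/r^2$ is nonnegative. By \eqref{decay}, $\chi=O(r^{1-N})$ and $\chi'=O(r^{-N})$. Let $w_\ell(r,t)$ be the coefficient of a spherical harmonic of degree $\ell\ge1$ in $w$.

For $\ell\ge2$, let $h$ be the regular radial solution of $Lh=\mu_\ell h/r^2$ that is positive near $0$. The Wronskian $r^{N-1}(\chi h'-\chi'h)$ has derivative $(\mu_\ell-\mu_1)r^{N-3}\chi h$. So $h>0$, and the Wronskian is bounded away from zero for $r\ge1$. Since $|h'|\lesssim h/r$ by the Harnack inequality, we get $h\gtrsim r$ for large $r$. Hence $z:=(|w_\ell|-\eps h)_+$ vanishes outside some $B_\rho$, and
\[
\frac d{dt}\int z^2dy\le-2(\mu_\ell-\mu_1)\rho^{-2}\int z^2dy .
\]
As $z$ is bounded for $t\le0$, it vanishes. Letting $\eps\to0$ gives $w_\ell=0$.

For $\ell=1$, put $P:=r^{N-1}\chi^2$ and $j:=P\,\partial_r(w_1/\chi)$. Then $j_t=P\,\partial_r(j_r/P)$; the term with $p$ drops out. By interior estimates $j=O(r^{\sigma-1})$ as $r\to\infty$, and $j\to0$ as $r\to0$, uniformly in $t$. The maximum principle for bounded solutions defined for all $t\le0$ gives $j=0$. So $w(\cdot,t)$ is a linear combination of the $\partial_iv$, and the orthogonality condition forces $w=0$.
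\end{proof}

\begin{prop}\label{p:center}
Assume {\rm(S)} and $a_->\gamma$, and assume that $\gamma=0$ or $k<\infty$. Take $J=I$. Then $|\xi'(t)|\lesssim t^{-\mu}$ for some $\mu>1$.
\end{prop}

\begin{proof}
By Lemmas \ref{l:upper} and \ref{l:lower} and by \eqref{KO}, there is $m\in(0,1]$ such that for large $t$ and large $r=|y|\le2\sqrt t$
\[
|U-\gamma|\lesssim r^{-m},\qquad |f'(s)|\lesssim r^{-2}\ \text{ for $s$ between $\gamma$ and $U$},\qquad f'(U)\le Cr^{-3}.
\]
Interior estimates give $|\nabla U|+r|\nabla^2U|\lesssim r^{-1-m}$ for $r\le\sqrt t$.

The vector $w:=y\wedge\nabla U$ has zero spherical means and satisfies $|w|\lesssim|\nabla U|$ by \eqref{jones}. It solves
\[
w_t=\Delta w+\xi'\cdot\nabla w+f'(U)w-\xi'\wedge\nabla U .
\]
From \eqref{centered} we obtain $\int y\,\Theta'(U)w_{ij}\,dy=0$ and
\[
\xi'\int\Theta(U)\,dy=\int y\,\big(\Theta'(U)f(U)-\Theta''(U)|\nabla U|^2\big)dy .
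\]
The last integral is controlled by the angular derivatives of the expression in parentheses. So $|\xi'|\lesssim\|w\|_{C^1(B_R)}$ for large $R$.

Put $\sigma:=1-m/2$, $\mu:=1+m/4$ and $\Lambda(\tau):=\sup_{T\le t\le\tau}t^\mu\|w(\cdot,t)\|_{C^1(B_R)}$. It suffices to bound $\Lambda$. Let $Y(r,t)$ be the root mean square of $w$ on $\partial B_r$. The Poincar\'e inequality on the sphere gives
\[
Y_t\le\Delta Y-\frac{N-1-C/r}{r^2}\,Y+C|\xi'|r^{-1-m},\qquad R\le r\le\sqrt t.
\]
Fix $R$ large, then $\eps$ small, then $T$ large. Since $\sigma<1$, the function $C'(1+\Lambda(\tau))t^{-\mu}r^\sigma$ is a supersolution for $R\le r\le\eps\sqrt t$, $T\le t\le\tau$, if $C'$ is large. It dominates $Y$ on the parabolic boundary, because $Y\lesssim r^{-1-m}$ and $2\mu=1+m+\sigma$. Hence it dominates $Y$ in the whole region.

If $\Lambda$ is unbounded, choose $\tau_n\to\infty$ at which the supremum defining $\Lambda(\tau_n)$ is attained. By the bounds just obtained and parabolic estimates, a subsequence of $\tau_n^\mu w(\cdot,\tau_n+\cdot)/\Lambda(\tau_n)$ converges, locally uniformly with its spatial gradient, for $t\le0$. The limit has norm $1$ in $C^1(B_R)$ at $t=0$. But each of its components satisfies the hypotheses of Lemma \ref{l:liouville}, a contradiction.
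\end{proof}

This proposition reduces Theorem \ref{t:center} to Theorem \ref{t:profile}. Indeed, suppose the profile is not constant and neither exception holds. By Lemma \ref{l:omega} we are in case (S). Then either Lemma \ref{l:nondeg} applies, or $\xi(t)$ converges by Proposition \ref{p:center}.

\section{Continua of Ground States}\label{s:cont}

In this section we suppose that $a_-<a_+$ and reach a contradiction. By Lemma \ref{l:omega} there are two types of tails.
\begin{enumerate}
\item[(T1)] $k>N/(N-2)$. Then for $s=\gamma+O(r^{2-N})$ we have
\begin{equation}\label{fbounds}
|f(s)|\lesssim r^{-N-1},\qquad|f'(s)|\lesssim r^{-3},\qquad|f''(s)|\lesssim r^{N-5}.
\end{equation}
\item[(T2)] $2\le k\le N/(N-2)$ and $\kappa<0$.
\end{enumerate}
In case (T2), every constant slightly above $\gamma$ is a supersolution, so $a_-=\gamma$ would imply $a_+=\gamma$. Hence $a_->\gamma$. We then use the function $\xi$ of Proposition \ref{p:center}, for which $\int^\infty t|\xi'|^2dt<\infty$.

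We fix a nontrivial compact interval $J\subset(a_-,a_+)$ on which $v_a-\gamma\lesssim r^{2-N}$ uniformly. In case (S) any interval will do. In case (F), the $v_a$ are superharmonic for $r\ge R_0$, with $R_0$ independent of $a\in I$, so
\begin{equation}\label{mono}
r^{N-2}(v_a(r)-\gamma)\ \text{ is nondecreasing for }r\ge R_0.
\end{equation}
Thus $A$ is lower semicontinuous. It is finite except at one point at most, and Baire's theorem provides $J$. In case (T1) we define $\xi$ using this $J$.

Let $\psi=\psi_a(r):=\partial_av_a(r)$. The next lemma shows that $\psi$ has a fixed sign for large $r$. We assume it to be positive; otherwise the same arguments apply with $-a$ as the parameter.

\begin{lemma}\label{l:tails}
There is $R_0$ such that $\psi\ne0$ for $a\in J$ and $r\ge R_0$. Uniformly in this range,
\begin{equation}\label{tails}
\psi+r|v_a'|\lesssim r^{2-N},\qquad r|\psi_r|+|\partial_a\psi|\lesssim\psi,\qquad s^{N-2}\psi(s)\le2r^{N-2}\psi(r)\ \text{ for }s\ge r,
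\end{equation}
and $\psi/|v_a'|\to\infty$ as $r\to\infty$. In case {\rm(S)}, $v_a(r)$ is strictly increasing in $a\in I$ for $r\ge R_0$. In case {\rm(T1)}, $\psi\asymp r^{2-N}$, the map $A$ is increasing and bi-Lipschitz on $J$, and $v_a'=A(a)(r^{2-N})'+O(r^{-N})$.
\end{lemma}

\begin{proof}
The difference $h$ of two profiles with parameters in $J$, or in $I$ in case (S), is $O(r^{2-N})$. It solves $\Delta h+ch=0$ with $c\le Cr^{-3}$. For large $r$, both $r^{-1/2}$ and $\zeta:=r^{2-N}(1-r^{-1/2})$ are supersolutions. By the maximum principle, $h$ has no zero in $[R_0,\infty)$ and $|h|/\zeta$ is nonincreasing there. Passing to the limit in difference quotients, and using $\psi\not\equiv0$, we get the same properties for $\psi$.

By \eqref{decay} and the Harnack inequality, each of $\psi$, $\chi:=-v_a'$ and $z:=v_a-\gamma$ has logarithmic derivative $O(1/r)$. In case (T1), the subsolution $r^{2-N}(1+r^{-1/2})$ gives $\psi\gtrsim r^{2-N}$. The remaining claims for (T1) follow by integrating $(r^{N-1}v_a')'=O(r^{-2})$.

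All the Wronskians below vanish at infinity. First,
\[
r^{N-1}\chi^2(\psi/\chi)'=(N-1)\int_r^\infty\chi\psi\,s^{N-3}ds\gtrsim r^{N-2}\chi\psi .
\]
So $(\psi/\chi)'\gtrsim(\psi/\chi)/r$, and $\psi/\chi\to\infty$.

Next we claim that $\int_{R_0}^\infty s|f''(v_a)|\psi\,ds\le C$. In case (T1) this follows from \eqref{fbounds}. In case (T2) we have $f(v_a)/z-f'(v_a)\asymp z^{k-1}$, and so
\[
-r^{N-1}z^2(\psi/z)'=\int_r^\infty\Big(\frac{f(v_a)}z-f'(v_a)\Big)z\psi\,s^{N-1}ds\gtrsim r^Nz^k\psi .
\]
Thus $r|f''(v_a)|\psi\lesssim-(\psi/z)'$, and the claim follows by integration.

Finally, for $a,b\in J$,
\[
r^{N-1}\psi_a\psi_b\Big(\ln\frac{\psi_b}{\psi_a}\Big)'=\int_r^\infty\big(f'(v_b)-f'(v_a)\big)\psi_a\psi_b\,s^{N-1}ds .
\]
The last bound in \eqref{tails} gives $|(\ln(\psi_b/\psi_a))'|\le4\int_r^\infty|f'(v_b)-f'(v_a)|\,ds$. Integrating in $r$ and using the claim, we get $|\ln(\psi_b/\psi_a)|\lesssim|b-a|$. This is the bound on $\partial_a\psi$.
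\end{proof}

For $r\ge R_0$ we may therefore define $\alpha(r,s)\in J$ by $v_{\alpha}(r)=s$. Put $\alpha_0(x,t):=\alpha(|x|,u(x,t))$. For $b\in J$, the inequality $\alpha_0>b$ is understood to mean $u>v_b(|x|)$, even where $\alpha_0$ is undefined, and similarly for $\alpha_0<b$. Lemma \ref{l:tails} gives the following stability property, uniformly while $\alpha$ is in a compact subset of the interior of $J$.
\begin{enumerate}
\item[(R)] The value $\alpha(r,s)$ changes by $o(1)$, as $r\to\infty$, when $r$ is changed by a bounded amount. In case (T1) the same holds when $s$ is changed by $O(r^{1-N})$.
\end{enumerate}
Let $b_0$ be the midpoint of $J$. Fix $\eta>0$ with $[b_0-10\eta,b_0+10\eta]\subset J$ and $\eta|\partial_a\psi|\le\psi/2$, and put $b_\pm:=b_0\pm3\eta$.

The main step is to show that the core of the solution cannot create a substantial excess or deficit in the tail.

\begin{lemma}\label{l:birth}
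For every large $R$ there is $T$ such that the following holds in $\{|x|\ge R\}\times[t_1,t_2]$ whenever $T\le t_1<t_2$.
\begin{enumerate}
\item If a component $\cC$ of $\{\alpha_0>b_+\}$ does not meet $\{t=t_1\}$, then $\alpha_0<b_++\eta$ on $\cC$.
\item If $|a(t)-b_0|\le5\eta$ on $[t_1,t_2]$ and a component $\cC$ of $\{\alpha_0<b_-\}$ does not meet $\{t=t_1\}$, then $\alpha_0>b_--\eta$ on $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tails $v_b-\gamma$ decay at most polynomially. So by \eqref{far}, all points with $|x|\ge Ct$ belong to $\{\alpha_0<b_-\}$ and are joined in that set to $\{t=t_1\}$. Hence in both cases $\cC\subset\{|x|\le Ct\}$.

We prove the first statement. The second is proved in the same way with the signs reversed, its extra hypothesis replacing \eqref{inJ} below. We choose $R$, then a radius $R_1\ge3R$, and then $T$. The symbol $o(1)$ refers to $T\to\infty$.

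\emph{Step 1: the core stays on the continuum.} Suppose the statement fails. Decreasing $t_2$, we may assume that $\alpha_0\le b_++\eta$ on $\cC$, with equality somewhere at $t=t_2$. The set $\cC$ remains relatively open and closed in $\{\alpha_0>b_+\}$. By the strong maximum principle for $u-v_{b_++\eta}$, equality holds at a point with $|x|=R$.

Let $\cT$ be the set of times at which $\cC$ contains a point with $|x|\le3R$ and $\alpha_0>b_++\eta/4$. This set is relatively open, $t_1\notin\cT$, and $t_2\in\cT$. We claim that for large $T$
\begin{equation}\label{inJ}
|a(t)-b_0|\le6\eta\qquad\text{for }t\in\cT.
\end{equation}
Consider a sequence of such situations with $T\to\infty$, in which $u(\cdot,t)\to v_a(|\cdot-x_0|)$ and the points in question converge to $x_1$. By (R),
\[
v_{b_++\eta/8}\le v_a\le v_{b_++2\eta}\quad\text{at }r=|x_1-x_0|.
\]
In case (S) this gives $a\in[b_+,b_++2\eta]$ by monotonicity in $a$. In case (F), \eqref{mono} shows that $A(a)>A(b_+)$, and that the limit of $u$ exceeds $v_{b_+}(|x|)$ on the whole ray $\{sx_1:s\ge1\}$, provided $R$ is large. Each compact initial segment of this ray, slightly perturbed, thus eventually lies in $\cC$, where $\alpha_0\le b_++\eta$. So $A(a)\le A(b_++\eta)$. Since $A$ is one-to-one on $I$, we get $a\in[b_+,b_++\eta]$. This proves \eqref{inJ}.

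By Lemma \ref{l:omega} and (R), it follows that
\begin{equation}\label{annulus}
|\alpha_0-a(t)|\le\eta/50\qquad\text{for }R\le|x|\le2R_1,\ t\in\cT.
\end{equation}
In particular, this annulus lies in $\cC$ for $t\in\cT$.

\emph{Step 2: correcting for the motion of the center.} Let
\[
\cM(t):=\sup_{t_1\le s<t}\frac1{t-s}\int_s^t|\xi'|\,d\tau,\qquad b(t):=b_++\frac\eta2+C_1\int_{t_1}^t\cM^2ds,
\]
where $C_1$ is fixed in Step 4. We have $|\xi'|\le\cM=o(1)$ almost everywhere. By the Hardy--Littlewood maximal theorem, $\int_{t_1}^\infty\cM^2dt=o(1)$. So $b(t)\le b_++3\eta/5$ for large $T$.

Let $\Gamma$ be a smooth radial function equal to $r^{2-N}$ for $r\ge1$. Put $\hat A(t):=A(b(t))$ in case (T1), and $\hat A:=0$ in case (T2). Define
\[
z(\cdot,t):=\int_{t_1}^t\hat A(s)\,\xi'(s)\cdot\nabla e^{(t-s)\Delta}\Gamma\,ds .
\]
This function has the form $\hat y\cdot Z_0(r,t)$, where $\hat y=y/r$. Write $\rho:=1+r$. We have $|\nabla^je^{\tau\Delta}\Gamma|\lesssim(\rho^2+\tau)^{-(N-2+j)/2}$ and, by radial symmetry, $|\nabla e^{\tau\Delta}\Gamma|\lesssim\rho(\rho^2+\tau)^{-N/2}$. Hence
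\begin{equation}\label{z}
|\nabla^jz|\lesssim\cM\rho^{3-N-j}\quad(j=0,1,2),\qquad|z|\lesssim\rho^{1-N}.
\end{equation}
For the last bound, integrate by parts in $s$; the function $\int_{t_1}^s\hat A\xi'$ is bounded because $\xi$ is bounded and $\hat A$ is bounded and monotone.

The function $\tilde U:=U-z$ solves
\begin{equation}\label{Ut}
\tilde U_t=\Delta\tilde U+f(\tilde U)+S,\qquad S:=\xi'\cdot\nabla(\tilde U-\hat A\Gamma)+\xi'\cdot\nabla z+f(\tilde U+z)-f(\tilde U).
\end{equation}
From now on we write $\alpha:=\alpha(|y|,\tilde U)$. By (R), for $|y|\ge2R$ it differs from $\alpha_0(y+\xi,t)$ by at most $\eta/50$ on $\cC$. Let $g:=(\alpha-b(t))_+$ at the points with $|y|\ge2R$ and $(y+\xi,t)\in\cC$, and let $g:=0$ at all other points with $|y|\ge2R$. Then $g$ is Lipschitz, has bounded support, vanishes at $t=t_1$, and satisfies $g\le\eta$. Put
\[
\cD(t):=\int_{\{g>0\}}\psi_\alpha^2|\nabla\alpha|^2dy,\qquad e(t):=\|u_t\|^2_{L^\infty(B_{2R_1})}+\cM^2 .
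\]
Here and below $\psi_\alpha$ is $\psi_a$ evaluated at $a=\alpha$. By \eqref{local}, $\int_{t_1}^\infty e\,dt=o(1)$.

For $t\in\cT$ let $B:=B_{2R}$ and
\[
\bar a:=\tilde U(0,t),\qquad w:=\tilde U-v_{\bar a},\qquad\|w\|:=\|w\|_{C^1(\overline B)} .
\]
Then $\bar a-a(t)=o(1)$, $\|w\|=o(1)$ and $|\bar a'|^2\lesssim e$. Also $|\alpha-\bar a|\le C_0\|w\|$ on $\partial B$, with $C_0$ depending on $R$.

\emph{Step 3: the tail controls the core.} We claim that for every $\eps>0$ there are $R_1$, $C$ and $T$ such that
\begin{equation}\label{coercive}
\|w\|^2\le\eps\cD+Ce\qquad\text{whenever }t\in\cT\text{ and }\bar a\ge b-C_0\|w\| .
\end{equation}
If not, we find for each $n$ a violation with $R_1=C=n$, at as late a time as we please. Along a subsequence $\bar a\to a\in J$. The functions $W:=w/\|w\|$ satisfy $\Delta W+c_nW=O(n^{-1/2})$ in $B_n$, where $c_n\to f'(v_a)$ locally uniformly.

Let $h:=(\alpha-\max\{\bar a,b\})_+/\|w\|$ for $2R\le r\le n$. Then $h\le C_0$ on $\partial B$, and $\int\psi_\alpha^2|\nabla h|^2\le1/\eps$. By the Cauchy--Schwarz inequality and \eqref{tails}, the mean of $h$ on $\partial B_r$ is at most
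\[
C_0+C\Big(\int_{2R}^rs^{1-N}\psi^{-2}ds\Big)^{1/2}\le C_0+C\,\frac{r^{(2-N)/2}}{\psi(r)} .
\]
Since $W\lesssim\psi\,(h+C_0)$, the spherical means of $W_+$ are bounded, independently of $r\le n$ and $n$. As $|W|=2W_+-W$, the ordinary differential equation for the spherical mean of $W$ then bounds $W$ in $L^1_{loc}$.

So a subsequence converges in $C^1_{loc}$ to a solution of $\Delta W+f'(v_a)W=0$ with $\|W\|=1$ and $W(0)=0$. By \eqref{centered} and \eqref{z}, $\int y\,\Theta'(v_a)W\,dy=0$. The spherical mean of $W$ is a regular radial solution vanishing at the origin, hence it is zero. The spherical means of $|W|$ are therefore bounded, and Lemma \ref{l:liouville} gives $W=0$. This contradiction proves \eqref{coercive}.

\emph{Step 4: the outer functional.} Let
\[
G_{out}(t):=\int_{\{g>0\}}\int_b^\alpha(s-b)\psi_s^2\,ds\,dy\asymp\int g^2\psi_\alpha^2\,dy .
\]
Then $G_{out}'\le\int g\psi_\alpha\tilde U_t-cC_1\cM^2\int g\psi_\alpha^2$ for some $c>0$. Since $\tilde U=v_\alpha(r)$ where $g>0$,
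\[
\psi_\alpha\big(\Delta\tilde U+f(\tilde U)\big)=\operatorname{div}(\psi_\alpha^2\nabla\alpha)-\psi_\alpha(\partial_a\psi)_\alpha|\nabla\alpha|^2 .
\]
By our choice of $\eta$, this gives
\[
\int g\psi_\alpha\big(\Delta\tilde U+f(\tilde U)\big)dy\le-\int_{\partial B}g\psi_\alpha^2\alpha_r-\frac12\cD .
\]
By \eqref{fbounds} and \eqref{z}, where $g>0$ we have
\[
S=\psi_\alpha\,\xi'\cdot\nabla\alpha+\hat y\cdot Z+S_1,\qquad Z(r,\alpha,t):=(v_\alpha'-\hat A\Gamma')\xi'+f'(v_\alpha)Z_0 .
\]
Here $S_1=0$ in case (T2), and $|S_1|\lesssim\cM^2\psi_\alpha$ in case (T1). We fix $C_1$ so that the contribution of $S_1$ is absorbed by the term containing $C_1$. The first term of $S$ contributes at most $\cD/8+C\cM^2G_{out}$.

For the second term we use that $\hat y$ has zero mean on spheres. The Poincar\'e inequality on each sphere gives
\[
\Big|\int g\psi_\alpha\,\hat y\cdot Z\,dy\Big|\lesssim\int_{\{g>0\}}\psi_\alpha|\nabla\alpha|\;r\big(|Z|+g|\partial_\alpha Z|\big)dy .
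\]
In case (T1), Lemma \ref{l:tails} and the choice of $\hat A$ give $r(|Z|+g|\partial_\alpha Z|)\lesssim\cM(g\psi_\alpha+r^{1-N})$. Since $r^{1-N}$ is square integrable outside $B$, the right side is at most $\cD/8+C\cM^2(1+G_{out})$. In case (T2) we have $r(|Z|+g|\partial_\alpha Z|)\lesssim|\xi'|r^{2-N}$, and $r\lesssim t$ on the support of $g$. So the right side is at most $\cD/8+Ct|\xi'|^2$. Altogether,
\begin{equation}\label{outer}
G_{out}'\le-\int_{\partial B}g\psi_\alpha^2\alpha_r-\frac14\cD+e_1(t)(1+G_{out}),\qquad e_1\ge0,\quad\int_{t_1}^\infty e_1\,dt=o(1).
\end{equation}

\emph{Step 5: the inner functional.} Put $G_{in}:=0$ if $t\notin\cT$, or if $t\in\cT$ and $\bar a\le b$. Otherwise put
\[
G_{in}(t):=\int_b^{\bar a}(s-b)\|\psi_s\|^2_{L^2(B)}\,ds+(\bar a-b)\int_B\psi_{\bar a}w\,dy .
\]
By \eqref{annulus} and the definition of $\cT$, we have $\bar a<b$ near every endpoint of $\cT$ that does not belong to $\cT$. So $G_{in}$ is Lipschitz. For $t\notin\cT$ we also have $g=0$ on $\partial B$.

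Let $t\in\cT$ and $\bar a>b$. On $\partial B$ we have $\psi_{\bar a}w_r-w\,\partial_r\psi_{\bar a}=\psi_\alpha^2\alpha_r+O(\|w\|^2)$. Since $\psi_{\bar a}$ solves the linearized equation, Green's formula gives
\[
\int_B\psi_{\bar a}\big(\Delta\tilde U+f(\tilde U)\big)dy=\int_{\partial B}\psi_\alpha^2\alpha_r+O(\|w\|^2).
\]
In $B$, the function $S$ equals the odd function $\xi'\cdot\nabla(v_{\bar a}-\hat A\Gamma)+f'(v_{\bar a})z$ up to $O(e+\|w\|^2)$. Hence $\int_B\psi_{\bar a}S=O(e+\|w\|^2)$. Differentiating $G_{in}$, and using \eqref{Ut}, $|\bar a'|^2\lesssim e$ and $0\le b'\lesssim e$, we obtain
\begin{equation}\label{inner}
G_{in}'\le(\bar a-b)\int_{\partial B}\psi_\alpha^2\alpha_r+C(e+\|w\|^2).
\end{equation}

\emph{Step 6: conclusion.} For $t\in\cT$, the boundary terms in \eqref{outer} and \eqref{inner} add up to
\[
\int_{\partial B}\big((\bar a-b)_+-(\alpha-b)_+\big)\psi_\alpha^2\alpha_r=O(\|w\|^2),
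\]
and they vanish unless $\bar a\ge b-C_0\|w\|$. The constants multiplying $\|w\|^2$ do not depend on $R_1$. So \eqref{coercive}, with $\eps$ small, absorbs these terms into $\cD/4+Ce$. Since $G_{in}\ge-o(1)$, the sum $G:=G_{in}+G_{out}$ satisfies
\[
G'\le C(e+e_1)(1+G),\qquad G(t_1)=0.
\]
By Gronwall's inequality $G(t_2)\le o(1)$. On the other hand, \eqref{annulus} gives $\bar a(t_2)-b(t_2)\ge\eta/4$. So $G(t_2)$ is bounded below by a positive constant independent of $T$. This is a contradiction.
\end{proof}

We can now count the regions of excess and deficit, much as one counts zeros in one dimension.

\begin{proof}[Proof of Theorem \ref{t:profile}]
Take $R$ large, and take $T$ so large that Lemma \ref{l:birth} holds for both $R$ and $R+2d$. Since $J\subset(a_-,a_+)$, there are arbitrarily late times $T<s_1<\tau_1<s_2<\tau_2<\cdots$ such that
\[
a(s_n)=b_0+5\eta,\qquad a(\tau_n)=b_0-5\eta,\qquad|a(t)-b_0|\le5\eta\ \text{ on }[s_n,\tau_n].
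\]
By (R) we may assume that $|\alpha_0-a(t)|<\eta$ for $R\le|x|\le R+2d$ at the times $s_n$ and $\tau_n$.

Call a point $(r,t)$ of the quadrant $Q:=\{r\ge R,\ t\ge T\}$ \emph{high} if $\alpha_0(\cdot,t)>b_0+\eta$ on the whole sphere $\partial B_r$. Call it \emph{low} if $\alpha_0(\cdot,t)<b_0-\eta$ on that sphere. By \eqref{jones} and (R), for $|x|\ge R$ we have the following two implications:
\begin{itemize}
\item if $\alpha_0(x,t)>b_+$ and $|x|\ge R+2d$, then $(|x|-2d,t)$ is high;
\item if $\alpha_0(x,t)<b_-$, then $(|x|+2d,t)$ is low.
\end{itemize}

At time $s_n$ we have $\alpha_0>b_++\eta$ on $\partial B_{R+2d}$. By the first part of Lemma \ref{l:birth}, this sphere is joined to $\{t=T\}$ by a path in $\{\alpha_0>b_+,\ |x|\ge R+2d,\ T\le t\le s_n\}$. This gives a curve $H_n\subset Q$ of high points from $(R,s_n)$ to $\{t=T\}$.

Next, let $\cC$ be the component of $\{\alpha_0<b_-,\ |x|\ge R,\ T\le t\le\tau_n\}$ that contains $\partial B_R\times\{\tau_n\}$. By the second part of Lemma \ref{l:birth} on $[s_n,\tau_n]$, it contains a point with $t=s_n$. Its projection to $Q$ avoids $H_n$. Hence $\cC$ contains no point with $|x|=R$ and $t\le s_n$.

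Suppose that $\cC$ does not meet $\{t=T\}$. Then $\cC\cap\{t\le s_n\}$ is nonempty and bounded. The function $v_{b_-}-u$ is positive in this set and vanishes on its parabolic boundary, which the maximum principle forbids. So $\cC$ meets $\{t=T\}$. Shifting a path in $\cC$ outwards by $2d$ and adding the segment $[R,R+2d]\times\{\tau_n\}$, we obtain a curve $L_n\subset Q$ of low points from $(R,\tau_n)$ to $\{t=T\}$.

A high curve cannot meet a low curve. The starting points of $H_1,L_1,H_2,L_2,\dots$ are ordered along $\{r=R\}$, so their endpoints on $\{t=T\}$ form an increasing sequence of radii. By \eqref{far}, the high points with $t=T$ form a bounded set. So this sequence has a finite limit $r_*$. By continuity, on $\partial B_{r_*}$ we have both $u(\cdot,T)\ge v_{b_0+\eta}(r_*)$ and $u(\cdot,T)\le v_{b_0-\eta}(r_*)$, which is impossible. Hence $a_-=a_+$.
\end{proof}

As explained at the end of Section \ref{s:center}, this also proves Theorem \ref{t:center}.

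\section{Bistable, Ignition and Monostable Nonlinearities}\label{s:classical}

Finally, we return to the nonlinearities of \cite{MZ1,MZ2}. Assume \eqref{condition}, and suppose that for some $\theta_0\in[0,1)$
\begin{equation}\label{types}
f>0\ \text{ in }(\theta_0,1),\qquad f<0\ \text{ in }(1,\infty).
\end{equation}
The nonlinearity is \emph{bistable} if $\theta_0>0$ and $f<0$ in $(0,\theta_0)$, of \emph{ignition} type if $\theta_0>0$ and $f=0$ in $[0,\theta_0]$, and \emph{monostable} if $\theta_0=0$. All solutions are then bounded. By a \emph{ground state} we mean a positive, radially decreasing solution of \eqref{stationary} that tends to zero at infinity.

\begin{thm}\label{t:classical}
Let $N\ge3$, let $f$ be smooth and of one of these three types, and let $\phi$ satisfy \eqref{initial}. Then exactly one of the following holds.
\begin{enumerate}
\item $u(x,t)\to1$ locally uniformly in $\R^N$.
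\item $u(x,t)\to0$ uniformly in $\R^N$.
\item $u(x+x_0(t),t)\to v(x)$ uniformly in $\R^N$, for a single ground state $v$ and some $x_0(t)\in\overline{B_d}$.
\end{enumerate}
In the third alternative $x_0$ can be taken independent of $t$, except possibly when $f$ is monostable and vanishes at $0$ to an order $k$ with $N/(N-2)<k\le p_S$.
\end{thm}

\begin{proof}
Since $\limsup_{t\to\infty}a(t)\le1$, we have $\gamma\le1$, and $\gamma=1$ gives the first alternative. If $\gamma=0$, Theorems \ref{t:profile} and \ref{t:center} give the second or the third. It remains to exclude $\gamma\in(0,\theta_0]$.

In the ignition case such a $\gamma$ is a zero of infinite order, so (S) holds. Lemma \ref{l:lower} then gives $V(0)>V(\gamma)$, which is false.

In the bistable case we would have $\gamma=\theta_0$ and $V(\gamma)>0$. Take $v\in\omega$, and let $\zeta$ be $v$ times a cutoff equal to $1$ in $B_R$ and to $0$ outside $B_{R+1}$. The left side of \eqref{droplim} is then at least $(V(\gamma)+o(1))|B_R|-CR^{N-1}$, which is unbounded as $R\to\infty$. This is again a contradiction.
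\end{proof}

Thus, for smooth nonlinearities and compactly supported data in dimensions $N\ge3$, convergence of threshold solutions to one ground state requires neither the symmetry of the data nor the hypotheses on the set of stationary solutions used in \cite{MZ2}.

\end{document}
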